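\documentclass[11pt]{article}
\usepackage{hyperref}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\title{Density of arithmetic isocrystals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cV}{\mathcal V}
\newcommand{\Fq}{\mathbf F_q}
\newcommand{\pf}{\noindent\textbf{Proof : }}

\begin{document}
\maketitle

\begin{center}\textbf{Abstract}\end{center}

Over a finite field, $F$-isocrystals have weights and $\ell$-adic companions. Over an infinite perfect field they have neither. We prove that they are nevertheless Zariski limits of isocrystals of the first kind, inside any Frobenius stable closed subspace of the moduli space of connections on a curve. This is a crystalline form of the strong density conjecture of Esnault and Kerz. It follows that, on a smooth projective variety over a finite field of odd characteristic, liftable or not, every semisimple $F$-isocrystal over any perfect extension has the Betti numbers of an $\ell$-adic local system. Moreover, every connected semisimple $p$-adic monodromy group of the geometric fundamental group is also an $\ell$-adic one.

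\tableofcontents

\section*{Introduction}

Let $X$ be a smooth projective variety over $\Fq$ and $k$ a perfect extension of $\Fq$. The convergent isocrystals on $X_k$ are the finitely presented modules on Le Stum's overconvergent site, and the cohomology of this site is their rigid cohomology \cite{LeStum}. They are meant to be the $p$-adic counterpart of $\ell$-adic local systems, and one would like to know that the two theories produce the same cohomology and the same monodromy groups.

This is understood for isocrystals with a Frobenius structure over a \emph{finite} field, which we call \emph{arithmetic}, because they have companions \cite{Abe,AE}. But the semisimple arithmetic isocrystals form a countable set. When $k$ is infinite, $F$-isocrystals come in continuous families: every $p$-adic representation of $\pi_1(X_{\overline{\mathbf F}_q})$ gives one. They have no Frobenius eigenvalues, so that their companions are not even defined. We show here that arithmetic isocrystals control them anyway.

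For a curve, connections of rank $n$ with integral coefficients on a lifting have a compact analytic moduli space $M$, and Frobenius pull-back defines a map $F : M \to M$. Its periodic points are the semisimple arithmetic isocrystals. Our first result (Theorem \ref{density}) is the following.

\begin{quote}\it
Let $Z \subset M$ be a nonempty closed analytic subspace stable under a power of $F$. Then $Z$ contains an arithmetic point. The Zariski closure of the arithmetic points of $Z$ contains every point of $Z$ that comes from an $F$-isocrystal over some perfect field.
\end{quote}

We then deduce the following in any dimension, with no lifting hypothesis (Theorem \ref{main}).

\begin{quote}\it
Let $E$ be a semisimple isocrystal of rank $n$ on $X_k$ that has a Frobenius structure, and let $\mathcal T$ be a finite set of representations of $\mathrm{GL}_n$. There exist an arithmetic isocrystal $E'$ and, for each $\ell \neq p$, an $\ell$-adic local system $E_\ell$, such that
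$$
\dim H^i_{\rm rig}(X_k, T(E)) = \dim H^i_{\rm rig}(X, T(E')) = \dim H^i(X_{\overline{\mathbf F}_q}, T(E_\ell))
$$
for all $i$ and all $T \in \mathcal T$. If the monodromy group of $E$ is connected semisimple, we may require that $E'$ and $E_\ell$ have this same geometric monodromy group.
\end{quote}

For example, if the geometric fundamental group of $X$ has a $p$-adic representation with infinite image, then it has an $\ell$-adic one.

Density of arithmetic points goes back to Drinfeld \cite{Drinfeld}. Esnault and Kerz \cite{EK} conjectured it for all Frobenius stable closed subsets of $\ell$-adic deformation spaces, and proved it for the whole deformation space of a curve. These arguments rest on de Jong's finiteness conjecture \cite{dJ}, whose analog for $\ell = p$ is false: there are nonconstant families of Frobenius periodic bundles \cite{Laszlo}. On the crystalline side, Esnault and Groechenig \cite{EG} obtained Frobenius structures on rigid connections. Recently, Abe and Yu \cite{AY} constructed the analytic map $F$ for liftable varieties and expressed the number of its fixed points by a Lefschetz formula. We do not know how to deduce from such a formula that a given subspace contains a periodic point.

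Our proof is global. We show that $F$ expands the determinant line bundle. Periodic points of polarized endomorphisms of projective varieties are dense \cite{Fakhruddin}, but $M$ is not projective and $F$ does not extend to its natural model. What we have instead is that $F$ sends $M$ into its interior, and hence acts on coherent cohomology by compact operators. Monsky \cite{Monsky} observed that such operators are sums of commutators in the absence of fixed points. The new point is that, for sufficiently negative line bundles, this holds \emph{in each cohomological degree separately}. There is then no alternating sum in which cancellation could occur.

Our results have limits. We assume that $p$ is odd and that $X$ is projective and defined over a finite field. We also do not prove density at a convergent isocrystal with no Frobenius structure of any kind.

In section 1, we fix the notion of isocrystal that we use. Section 2 contains two lemmas on semilinear compact operators. They are used in section 3 to prove a general theorem on periodic points, which does not involve isocrystals. In section 4, we apply it to curves. In section 5, we show that the isocrystals on $X$ form a closed subspace of the moduli space of a finite family of curves. Section 6 contains the applications to cohomology and monodromy.

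\section*{Conventions}

The prime $p$ is odd, $\cV = W(\Fq)$ and $K = \cV[1/p]$. The variety $X$ is smooth, projective and geometrically connected over $\Fq$, and $F$ is the $q$-th power Frobenius. A \emph{coefficient field} is a complete discretely valued extension $L$ of $K$ with perfect residue field. Analytic spaces are strict Berkovich spaces, and coherent cohomology is taken for the Grothendieck topology. A point is \emph{rigid} if it is defined over a finite extension of $K$. Zariski closures are analytic and taken over $K$.

\section{Isocrystals}

Let $Y$ be a smooth variety over $\Fq$ and $A$ a $p$-adically complete $\cV$-algebra. A \emph{crystal} on $Y$ over $A$ assigns to each formal lifting $\mathcal U$ of an affine open subset a finitely presented module on $\mathcal U \widehat\otimes A$ with an integrable $A$-linear connection, together with the usual transition isomorphisms. We do not require nilpotence: since $p$ is odd, the Taylor series comparing two liftings of a morphism always converges. Crystals can therefore be pulled back along any morphism of smooth varieties. If $Y$ lifts, or if $pA = 0$, a crystal is just a module with an integrable connection.

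An \emph{isocrystal} over a coefficient field $L$ is a crystal over $\cO_L$ up to isogeny. Its realizations are vector bundles. It is \emph{nilpotent} if the reduction of a lattice has nilpotent $p$-curvature. This says that the coordinate derivations have spectral norm less than $1$, so it depends only on the semisimplification.

If $k$ is the residue field of $L$, the convergent isocrystals on $X_k/L$ form a full subcategory, stable under subquotients, of the category of nilpotent isocrystals (\cite{Berthelot}, 2.4). We write $H^i(X,E)$ for de Rham (that is, crystalline) cohomology. It is rigid cohomology when $E$ is convergent.

\begin{dfn}
An isocrystal $E$ over $L$ is \emph{quasi-periodic} if $F^{m*}E \simeq E \otimes_{L,\tau} L$ for some $m \geq 1$ and some isometric $K$-automorphism $\tau$ of $L$. It is \emph{arithmetic} if $L/K$ is finite and one can take $\tau = \mathrm{Id}$.
\end{dfn}

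An $F$-isocrystal on $X_k$ in the usual sense is quasi-periodic, with $\tau$ a negative power of the Frobenius of $L$. A quasi-periodic isocrystal is nilpotent, and even convergent by Dwork's trick. We may replace $\Fq$ by a finite extension at any time: we then replace $L$ by a finite unramified extension and $\tau$ by an extension of one of its powers.

We fix an ample line bundle on $X$ and denote by $P$ the Hilbert polynomial of $\cO_X$. A lattice is \emph{semistable} if its reduction is torsion free and Gieseker semistable as a module with connection.

\begin{lem} \label{lattice}
\begin{enumerate}
\item A simple isocrystal on $X$ has a semistable lattice.
\item A semisimple quasi-periodic isocrystal of rank $n$ has a semistable lattice with Hilbert polynomial $nP$. On a curve, this holds for every semisimple isocrystal.
\end{enumerate}
\end{lem}

Arguments of this kind appear in \cite{ES}.

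\pf
A reflexive lattice has torsion free reduction. We apply Langton's elementary modifications to it, as in \cite{HL}, Theorem 2.B.1, using horizontal subsheaves. If the process does not stop, it produces compatible flat horizontal quotients modulo all powers of the uniformizer, of rank strictly between $0$ and the rank of the lattice. Their limit contradicts simplicity.

Let $E$ be semisimple and quasi-periodic. The exact functor $(\tau^{-1})^*F^{m*}$ preserves ranks and fixes $E$. By counting lengths, it permutes the simple factors, which are therefore quasi-periodic. We may thus assume that $E$ is simple. The class $e \in K_0(X_k)$ of the reduction of a lattice does not depend on the lattice. If $\beta$ is an $i$-dimensional cycle defined over $\Fq$, the number $\mathrm{ch}_i(e)\cdot\beta$ is multiplied by $q^i$ under $F^*$ and is preserved by $\tau$. It must vanish for $i > 0$, and Riemann--Roch gives the Hilbert polynomial. On a curve, it is enough to note that a bundle with a connection in characteristic zero has degree zero.
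$\Box$

\section{Compact operators}

We fix a coefficient field $L$ and an isometric $K$-automorphism $\tau$. We use the theory of \cite{Serre}. Banach spaces over $L$ are orthonormalizable and closed subspaces have complements. A compact linear operator $u$ has a trace, with $|\tr u| \leq \|u\|$ and $\tr(uv) = \tr(vu)$, and a Fredholm determinant with coefficients $\pm\tr \Lambda^j u$.

The first lemma is an elementary analog of the Oseledets--Ruelle splitting.

\begin{lem} \label{split}
Let $\varphi$ be a compact $\tau$-semilinear operator on a Banach space $V$. For all $\epsilon > 0$ outside a countable set, there is a $\varphi$-stable decomposition $V = V' \oplus V''$, with $V'$ of finite dimension and $\varphi$ bijective on $V'$, such that
$$
\epsilon^n \|\varphi^{-n}_{|V'}\| \to 0 \quad \mathrm{and} \quad \epsilon^{-n}\|\varphi^n_{|V''}\| \to 0.
$$
It is functorial for continuous linear maps that commute with the operators.
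\end{lem}

We call $V'$ the \emph{fast} part and $V''$ the \emph{slow} part.

\pf
Let $\sigma_1(n) \geq \sigma_2(n) \geq \cdots$ be the absolute values of the elementary divisors of $\varphi^n$. Then $\|\Lambda^j\varphi^n\| = \sigma_1(n)\cdots\sigma_j(n)$ is submultiplicative in $n$. Hence the limits $\mu_j = \lim \sigma_j(n)^{1/n}$ exist, and they tend to $0$ by compactness. We take $\epsilon$ different from all $\mu_j$. If $\epsilon > \mu_1$, we set $V' = 0$. Otherwise, let $\mu_j > \epsilon > \mu_{j+1}$.

Gaussian elimination gives an orthogonal decomposition $V = U \oplus S$, depending on $n$, such that $U$ has dimension $j$ and carries the first $j$ elementary divisors, and $\|\varphi^n_{|S}\| = \sigma_{j+1}(n)$. Put $I = \varphi^n U$, and let $\delta_n \leq 1$ be the absolute value of the determinant of the projection $I \to U$ in orthonormal bases. We have
$$
\|\Lambda^j\varphi^{2n}\| \leq \|\Lambda^j \varphi^n\|^2 \max\big(\delta_n,\ \sigma_{j+1}(n)/\sigma_j(n)\big),
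$$
and therefore $\delta_n^{1/n} \to 1$. For large $n$, it follows that $V = I \oplus S$, with projections of norm at most $\delta_n^{-1}$. In this decomposition, $\varphi^n$ is the sum of a bijection of $I$ that multiplies norms by at least $\delta_n\sigma_j(n)$, and an operator of norm at most $\sigma_{j+1}(n)/\delta_n$. We fix $n$ such that
$$
\sigma_{j+1}(n)/\delta_n < \epsilon^n < \delta_n\sigma_j(n).
$$
Direct image by $\varphi^n$ is then a strict contraction on graphs of linear maps $I \to S$ of norm at most $1$. Inverse image is a strict contraction on graphs of maps $S \to I$. The two fixed graphs give the required decomposition for $\varphi^n$.

Finally, $V''$ is the set of $v$ with $\epsilon^{-i}\|\varphi^i v\| \to 0$, and $V'$ is the set of $v$ that have a backward orbit $(v_i)$ with $\epsilon^i\|v_i\| \to 0$. This proves stability under $\varphi$ and functoriality.
$\Box$

\begin{lem} \label{traceless}
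Let $V = V_0 \widehat\otimes_K L$, with $\tau$ acting on the second factor, and let $\varphi$ be compact and $\tau$-semilinear. Write $\varphi^n = u_n \circ \tau^n$. If $\tr(u_n^i) = 0$ for all $n, i \geq 1$, then the fast part of $V$ is zero for every $\epsilon$.
\end{lem}

\pf
Assume that $\dim V' = j > 0$. Since the characteristic is zero, we have $\tr\Lambda^j u_n = 0$. Let $v$ generate $\Lambda^jV'$, and let $\xi$ be the linear form on $\Lambda^j V$ with $\xi(v) = 1$ that vanishes on the stable complement. If $\Lambda^j\varphi^n(v) = c_n v$, the norm of $\Lambda^j\varphi^n$ on this complement is $o(|c_n|)$. Up to such an error, $\Lambda^j u_n$ is the operator of rank one
$$
w \mapsto c_n\,\tau^n(\xi(\tau^{-n}w))\,v.
$$
Taking traces, we find that $\xi(\tau^{-n}v) \to 0$.

Choose $0 < \delta < \|\xi\|^{-1}$, a subspace $H \subset \Lambda^jV$ of finite dimension defined over $K$, and $v' \in H$ with $\|v - v'\| \leq \delta$. Let $H_N$ be the lattice of $H$ generated by the ball of radius $\delta$ and the vectors $\tau^{-n}v'$ for $n \geq N$. We have $H_N = \tau^{-N}H_0 \subset H_0$. Both lattices have the same index in a large ball, so they are equal. Thus $v' \in H_N$, and
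$$
1 = |\xi(v)| \leq \max\big(\delta\|\xi\|,\ \sup_{n \geq N}|\xi(\tau^{-n}v)|\big).
$$
This is false for large $N$.
$\Box$

\section{Periodic points}

This section depends only on the previous one.

\begin{dfn} \label{pol}
A \emph{polarized contraction} is a compact analytic space $Z$ over $K$, with a morphism $F : Z \to Z$ and a line bundle $\Theta$, such that:
\begin{enumerate}
\item some sections $a_0, \ldots, a_r$ of $\Theta$ define a monomorphism $Z \to \mathbf P^r$, and for any coherent sheaf $\mathcal F$, the sheaf $\mathcal F \otimes \Theta^k$ is acyclic and globally generated for large $k$;
\item $F^*\Theta \otimes \Theta^{-2}$ is globally generated;
\item $F(Z)$ is contained in the interior of $Z$.
\end{enumerate}
\end{dfn}

These conditions pass to powers of $F$ and to stable closed subspaces. Throughout the section, we fix a polarized contraction and assume that \emph{the spaces $\Fix(F^m)$ are finite and reduced for all $m \geq 1$}. We cover $Z$ by $d+1$ affinoid domains, so that coherent cohomology vanishes above degree $d$. We write
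$$
\cL_m(a,b) = F^{m*}\Theta^a \otimes \Theta^{-b}.
$$

\begin{lem} \label{vanish}
There exist $c, k_0 \geq 0$ such that $\cL_m(a,b)$ is acyclic whenever $m \geq 0$, $a \geq c$ and $2^m(a-c) - b \geq k_0$.
\end{lem}

\pf
Choose $k_0$ such that $\Theta^k$ is acyclic for $k \geq k_0$. This settles the case $m = 0$.

Let $\mathcal P = F^*\Theta\otimes\Theta^{-2}$. By condition 2, $\bigoplus_a \mathcal P^a$ is a finitely generated graded module over a polynomial algebra $\mathcal S$ on $\cO_Z$. Any such module is a quotient of a finite sum of modules $\Theta^{-e}\otimes \mathcal S(-j)$, and the kernel is again finitely generated. We repeat this $d+1$ times and let $c$ bound the exponents $e$. In degree $a$, we obtain an exact sequence
$$
\mathcal F_d \to \cdots \to \mathcal F_0 \to F^*\Theta^a \to 0
$$
in which each $\mathcal F_i$ is a finite sum of bundles $\Theta^k$ with $k - c \geq 2(a-c)$. It is locally split, and so remains exact after applying $F^{(m-1)*}$ and twisting by $\Theta^{-b}$. The lemma follows by induction on $m$.
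$\Box$

Acyclicity is preserved by extension of scalars to a coefficient field $L$. The next lemma is standard.

\begin{lem} \label{null}
Let $\cL$ and $\mathcal N$ be line bundles on $Z_L$, and let $g_1, \ldots, g_t$ be sections of $\mathcal N$ whose space of zeros $Y$ is finite. If $\cL\otimes\mathcal N^{-j}$ is acyclic for $1 \leq j \leq d+1$, then any section of $\cL$ that vanishes on $Y$ has the form $\sum g_iu_i$ with $u_i \in \Gamma(\cL\otimes\mathcal N^{-1})$.
\end{lem}

\pf
Let $\mathcal B_j \subset \mathcal Z_j$ be the boundaries and cycles of the Koszul complex twisted by $\cL$. The quotient has finite support, so $H^j(\mathcal B_j) \to H^j(\mathcal Z_j)$ is surjective for $j \geq 1$. By hypothesis, $H^j(\mathcal B_j)$ injects into $H^{j+1}(\mathcal Z_{j+1})$ for $1 \leq j \leq d$. Since $H^{d+1}$ vanishes, we get $H^1(\mathcal Z_1) = 0$, which is the assertion.
$\Box$

Coherent cohomology is computed by bounded \v Cech complexes of Banach spaces. We denote by $\overline H^i$ the quotient of the cocycles by the closure of the coboundaries. Exact complexes of Banach spaces split, so $\overline H^i$ does not depend on the covering, and it commutes with $\widehat\otimes L$.

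By condition 3, there exist a finite affinoid covering $\mathfrak U$ and a refinement $\mathfrak U'$ such that $F^m$ sends each member of $\mathfrak U'$ into the interior of a member of $\mathfrak U$. Pull-back by $F^m$ is then compact on \v Cech complexes. A section $s$ of $\cL_m(k,k')$ therefore defines a compact operator
$$
[s] = s\cdot F^{m*} : \overline H^i(Z_L,\Theta^{-k}) \to \overline H^i(Z_L,\Theta^{-k'}),
$$
and we have $[s]\circ[s'] = [s\cdot F^{m*}s']$.

The following proposition is the heart of the argument.

\begin{prop} \label{trace}
Let $k \geq k_1 := k_0 + 2c + 3(d+1)$ and $m \geq 1$. If $s \in \Gamma(Z_L,\cL_m(k,k))$ vanishes on $\Fix(F^m)$, then $[s]$ has trace zero on each $\overline H^i(Z_L,\Theta^{-k})$.
\end{prop}

\pf
The space $\Fix(F^m)$ is defined by the sections $a_\alpha F^{m*}a_\beta - a_\beta F^{m*}a_\alpha$ of $\Theta\otimes F^{m*}\Theta$. By Lemma \ref{vanish}, the bundles $\cL_m(k-j,k+j)$ are acyclic for $j \leq d+1$. Lemma \ref{null} then allows us to assume that
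$$
s = (a_\alpha F^{m*}a_\beta - a_\beta F^{m*}a_\alpha)\,u, \qquad u \in \Gamma(\cL_m(k-1,k+1)).
$$
This means that $[s] = a_\alpha[u]a_\beta - a_\beta[u]a_\alpha$. Both terms have the same trace as the operator $a_\alpha a_\beta[u]$ on $\overline H^i(Z_L,\Theta^{1-k})$.
$\Box$

\begin{thm} \label{periodic}
\begin{enumerate}
\item If $Z$ is not empty, then $F$ has a periodic rigid point.
\item Let $x \in Z(L)$ satisfy $F^m(x) = \tau(x)$ for some $m \geq 1$ and some isometric $K$-automorphism $\tau$ of $L$. Then $x$ lies in the Zariski closure $W$ of the periodic rigid points.
\end{enumerate}
\end{thm}

\pf
We argue by contradiction and treat both assertions together. In the first case, we assume that $W$ is empty, and set $L = K$ and $\tau = \mathrm{Id}$. In the second one, we assume that $x \notin W(L)$.

Fix $a \geq k_1$. By condition 1, there are sections $b_1, \ldots, b_t$ of $\Theta^a$ on $Z_L$ that generate the unit ideal in the first case, and the ideal of $x$ in the second one. After replacing $F^m$ and $\tau$ by the same power, we may assume that $\cL_m(a,aj)$ is acyclic for $j \leq d+1$. Let $\Phi = F^{m*}\otimes\tau$. In the second case, $\Phi(b_i)$ vanishes at $x$. In both cases, Lemma \ref{null} gives
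$$
\Phi(b_i) = \sum_j A_{ij}b_j, \qquad A_{ij} \in \Gamma(Z_L, \cL_m(a,a)).
$$
The matrices $\Lambda^jA$ make $\Phi$ act on the Koszul complex $\mathcal K$ of the $b_i$, whose terms are $\mathcal K_j = \Theta^{-aj}\otimes\Lambda^jL^t$.

In the first case, we let $\mathcal C$ be the truncation $\mathcal K_{\geq 1}$, with this action. It is a resolution of $\cO_Z$. One of its hypercohomology spaces is therefore $\Gamma(Z,\cO_Z)$, and the element $1$ is fixed.

In the second case, we choose $k \geq k_1$ such that the ideal of $W$ twisted by $\Theta^k$ is globally generated. Since $\cL_m(k,2k)$ is globally generated, there is a section $s_0 \in \Gamma(Z,\cL_m(k,k))$ that vanishes on $W$ but not at $x$. We let $\mathcal C = \mathcal K\otimes\Theta^{-k}$ and multiply the action by $s_0$. The homology sheaves of $\mathcal C$ are supported at $x$. Its hypercohomology in degree zero is thus the fibre of $\Theta^{-k}$ at $x$, and the action on this line is nonzero.

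Let $D$ be the total \v Cech complex of $\mathcal C$ for the covering $\mathfrak U$, filtered by the Koszul degree. Restriction to $\mathfrak U'$ is a quasi-isomorphism on the graded pieces, and so has a continuous filtered homotopy inverse. Composing the action with this inverse, we get a compact semilinear filtered endomorphism $\varphi$ of $D$. In both cases, we have found a Hausdorff cohomology space of $D$ containing a class $z \neq 0$ with
\begin{equation} \label{lower}
\|\varphi^n z\| \geq \gamma^n\|z\| \quad \textrm{for some } \gamma > 0 \textrm{ and all } n.
\end{equation}
We apply Lemma \ref{split} with $\epsilon < \gamma$, chosen outside the exceptional sets of the finitely many spaces involved. It splits $D = D'\oplus D''$ as a filtered complex.

The spaces $\overline H^i(\mathrm{gr}_jD)$ are finite sums of copies of $\overline H^i(Z_L,\Theta^{-k'})$ for some $k' \geq k_1$. On such a space, write $\varphi^n = u_n\circ\tau^n$. Every positive power of $u_n$ is a matrix of operators $[s]$, where $s$ is a section of some $\cL_{m'}(k',k')$. These sections vanish on $W$: this is vacuous in the first case, and they are multiples of $s_0$ in the second one. As $\Fix(F^{m'})$ is reduced, they vanish on it. Proposition \ref{trace} and Lemma \ref{traceless} show that the fast part of $\overline H^i(\mathrm{gr}_jD)$ is zero.

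But $\mathrm{gr}_jD'$ is a direct factor of finite dimension of $\mathrm{gr}_jD$, so its cohomology embeds in this fast part. Each $\mathrm{gr}_jD'$ is therefore acyclic, and so is $D'$. It follows that $z$ is represented by a cocycle of $D''$, and $\|\varphi^nz\| = o(\epsilon^n)$. This contradicts (\ref{lower}).
$\Box$

\section{Curves}

Let $C$ be a smooth projective geometrically connected curve of genus $g$ over $\Fq$, with a rational point. We lift it to a curve $\mathcal C$ over $\cV$ with a section $o$, and we fix a rank $n$.

We recall the following from \cite{Simpson}, Theorem 4.7, and \cite{Langer14}, Theorem 1.1. There is a $\cV$-scheme $R$, with an action of $G = \mathrm{SL}_N$, that carries a family $\cE$ containing all semistable connections of rank $n$ and degree $0$. We replace it by its maximal flat closed subscheme. Its quotient $\cM$ is quasi-projective, and the geometric points of $\cM_K$ are the semisimple connections. The map $R \to \cM$ is locally of the form $\Spec A \to \Spec A^G$. It is surjective on $\cO_{\overline K}$-points, because invariant closed subsets have closed images after any base change \cite{Seshadri}. The polarization of the construction is a positive power of $\det\cE_o$, as is
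$$
\Theta(\cE) = (\det R\Gamma(\mathcal C,\cE))^{-1}\otimes(\det\cE_o)^{1-g},
$$
where $R\Gamma$ is coherent cohomology. A power of $\Theta(\cE)$ thus descends to an ample bundle on $\cM$.

In characteristic $p$, the characteristic polynomial of the $p$-curvature makes the moduli space of semistable connections proper over an affine scheme. This holds in any dimension (\cite{Langer21}, Theorem 5.2). In particular, the special fibre of $\cM$ is proper over an affine scheme and its nilpotent locus is proper.

We denote by $M$ the generic fibre of the formal completion $\widehat{\cM}$, and by $M^\circ \subset M$ the tube of the nilpotent locus. This tube is open in the analytification of a projective closure of $\cM$, so it has no boundary. By Lemma \ref{lattice}, any isocrystal $E$ of rank $n$ over $L$ has a class $[E] \in M(L)$, which lies in $M^\circ$ if and only if $E$ is nilpotent.

\begin{prop} \label{versch}
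There is a morphism $F : M \to M^\circ \subset M$ with $F([E]) = [F^*E]$, and a line bundle $\Theta$ such that $(M,F,\Theta)$ is a polarized contraction.
\end{prop}

On $M^\circ$, the morphism is due to Abe and Yu (\cite{AY}, Theorem 6.4.4). We obtain it again along with the polarization.

\pf
The crystal $F^*\cE$ is an equivariant vector bundle on $\mathcal C\times\widehat R$. Modulo $p$, its cohomology is that of $\cE\otimes F_*\cO_C$, and its fibre at $o$ is $\cE_o$. Since $\mathrm{Pic}^0(C)(\Fq)$ is finite, we have
$$
[F_*\cO_C] = q[\cO_C] + (q-1)(g-1)[\cO_o]
$$
in $K_0(C)$ up to torsion. Let $\Theta$ and $\Theta'$ be the same sufficiently divisible power of $\Theta(\cE)$ and $\Theta(F^*\cE)$. Then $\Theta$ descends to a very ample bundle on $\cM$, and the equivariant bundle $\mathcal Q = \Theta'\otimes\Theta^{-q}$ is trivial modulo $p$.

We show that a power of $\mathcal Q$ descends to $\widehat{\cM}$. On a chart $\Spec A$, the groups $H^i(G,A)$ are finite modules over $A^G$ (\cite{vdK}, Corollary 1.2). They are torsion for $i > 0$, so $H^1$ and $H^2$ are killed by some $p^e$. It follows that the completed Hochschild complex has $H^0 = \widehat{A^G}$ and that its $H^1$ is killed by $p^e$. Lift the invariant generator of $\mathcal Q/p$ to a generator $w$ over $\widehat A$. The action on $w$ is given by $\exp(p\zeta)$ for an additive cocycle $\zeta$. If $p^e\zeta$ is the coboundary of $f$, then $\exp(-pf)w^{p^e}$ is an invariant generator of $\mathcal Q^{p^e}$. Two such generators differ by an invariant unit congruent to $1$ modulo $p$.

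After passing to a power, $\Theta'$ is therefore a line bundle on $\widehat{\cM}$ congruent to $\Theta^q$ modulo $p$. Serre's theorems hold on the special fibre, and hence on $\widehat\cM$ for any line bundle with ample reduction. This gives condition 1 of Definition \ref{pol}. Since $q > 2$, it also shows that $\Theta'\otimes\Theta^{-2}$ is globally generated after passing to a further power.

By formal GAGA, $F^*\cE$ is an algebraic family over $\widehat A$. Connections in characteristic zero are semistable, so we get a morphism $\Spec\widehat A[1/p] \to \cM_K$ that pulls $\Theta$ back to $\Theta'$. The projective coordinates of $\cM$ pull back to invariant sections, that is, to sections of $\Theta'$ on $M$. They have no common zero because $\widehat R_K \to M$ is surjective. They satisfy the equations of $\cM$ because $\widehat{A^G} \to \widehat A$ is injective. They thus define $F : M \to \cM_K^{\rm an}$ with $F^*\Theta = \Theta'$.

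Finally, $F^*E$ is always nilpotent. The complement of $F^{-1}(M^\circ)$ is then a compact analytic domain with no rigid point, so it is empty.
$\Box$

The next result is essentially in \cite{AY}, section 7.3. We include a short proof.

\begin{prop} \label{reduced}
The periodic rigid points of $M$ are the classes of semisimple arithmetic isocrystals, and each $\Fix(F^m)$ is finite and reduced.
\end{prop}

\pf
Let $y = [E]$ be fixed by $F^m$, with $E$ semisimple. Since $F^{m*}E$ has the same length as $E$, the simple factors of $E$ remain simple, and $F^{m*}E \simeq E$.

It remains to show that $1$ is not an eigenvalue of $F^m$ on the cotangent space at $y$. We may replace $m$ by a multiple and extend the scalars. We may then assume that each simple factor is absolutely simple and has a Frobenius structure with determinant of finite order. It is pure of weight $0$ by \cite{Abe}, so that $H^1(C,\mathrm{End}\,E)$ is pure of weight $1$ by \cite{Kedlaya}.

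Let $B$ be the miniversal deformation ring of $E$. By versality, $F^{m*}$ induces an endomorphism of $B$, which acts on the tangent space $H^1(C,\mathrm{End}\,E)$ as Frobenius. Its eigenvalues on $\mathfrak m_B/\mathfrak m_B^j$ therefore have positive weight. The classifying map $\widehat\cO_{M,y} \to B$ is equivariant, and it is injective by Luna's slice theorem. By Chevalley's lemma, $\mathfrak m_y/\mathfrak m_y^2$ is a subquotient of some $\mathfrak m_B/\mathfrak m_B^j$.
$\Box$

Both propositions hold equally for a finite family of curves, with $M$ and $M^\circ$ replaced by products. Theorem \ref{periodic} now gives:

\begin{thm}[Density theorem] \label{density}
Let $M$ be the moduli space of a finite family of curves, and $Z \subset M$ a nonempty closed analytic subspace stable under a power of $F$. Then $Z$ contains an arithmetic point. The Zariski closure of the arithmetic points of $Z$ contains every $x \in Z(L)$ with $F^m(x) = \tau(x)$ for some $m$ and $\tau$, and in particular every class of a quasi-periodic isocrystal that lies in $Z$. $\Box$
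\end{thm}

Unlike in the $\ell$-adic conjecture, one cannot ask for density in the whole of $Z$. Let $\mathcal C$ be the canonical lifting of an ordinary elliptic curve, with invariant form $\omega$, and let $Z$ be the disc of connections $d + t\omega$ with $|t| \leq 1$. Then $F$ multiplies $t$ by a nonunit, and the origin is the only arithmetic point.

\section{Restriction to curves}

We embed $X$ in a projective space by the cube of a very ample bundle. By a \emph{linear curve}, we mean a smooth transversal linear section of dimension one, defined over a finite extension of $\Fq$. If $X$ is a curve, this means $X$ itself.

We first need a Lefschetz theorem. For convergent isocrystals, it is due to Lazda and P\'al \cite{LP}. We adapt their method, which comes from dos Santos \cite{dS}, to isocrystals that need not converge.

\begin{lem} \label{family}
Let $Y \to B$ be a smooth projective family of geometrically connected curves, with a section, over a smooth geometrically connected affine variety. Let $E$ be an isocrystal on $Y$ that is constant along the section, with value $E_0$. If a subspace $V \subset E_0$ comes from a subobject of $E$ on one rational fibre, it comes from a subobject of $E$ on $Y$.
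\end{lem}

\pf
The family and its section lift to $\mathcal Y \to \mathcal B$, and $E$ is a connection on $\mathcal Y_L$. Subbundles of rank $\dim V$ that are horizontal along the fibres are parametrized by a closed subspace $Q$ of a relative Quot space, which is proper over $\mathcal B_L$. Such a subbundle is determined by its value along the section. Hence $Q \to \mathrm{Gr}(E_0)\times\mathcal B_L$ is a proper monomorphism, that is, a closed immersion.

On the first neighborhood of the diagonal of $\mathcal B_L$, the two pull-backs of $\mathcal Y_L$ are deformations of the same family. Their categories of relative connections are canonically equivalent. This equivalence matches the two pull-backs of $E$, compatibly with the trivialization along the section. The ideal of $Q$ is therefore stable under the derivations of $\mathcal B_L$, and $Q = Q_0\times\mathcal B_L$. By hypothesis $V \in Q_0$. The constant section $V$ is horizontal, so it defines a subbundle stable under the full connection.
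$\Box$

\begin{prop} \label{lefschetz}
If $E$ is an isocrystal on $X$ and $C$ is a linear curve, restriction is a bijection from subobjects of $E$ to subobjects of $E_{|C}$. In particular, restriction is fully faithful and commutes with semisimplification.
\end{prop}

\pf
A subobject is determined by its fibre at a point. This gives injectivity and, by Galois descent, allows finite extensions of the base fields. Fix $x \in C$ and let $V \subset E_x$ be the fibre of a subobject on $C$. The linear curves through $x$ are parametrized by an open subset of a Grassmannian, and $x$ defines a section of this family along which $E$ is constant. By Lemma \ref{family}, $V$ comes from a subobject on every linear curve $C'$ through $x$.

Let $S$ be a transversal hyperplane section of $C'$ that avoids $x$. The blowing up of $X$ along $S$ is fibered in curves over a projective space, $C'$ is a smooth fibre, and $E$ is constant along an exceptional section. Lemma \ref{family} extends the subobject from $C'$ to an open neighborhood of $C'\setminus S$ in $X$. By Bertini's theorem, these neighborhoods cover $X$. They all contain $x$, and the subobjects all have fibre $V$ there, so they glue. Full faithfulness follows by considering graphs.
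$\Box$

We now put the isocrystals on $X$ in a family. Since $X$ may not lift, we start in characteristic $p$ and deform. To remove automorphisms, we use framings in the manner of \cite{HL95}.

\begin{prop} \label{moduli}
Fix $n$. After a finite extension of $\Fq$, there exist a finite nonempty family of linear curves, with moduli space $M$, and a family $\cE$ of isocrystals of rank $n$ on $X$ parametrized by an analytic space $N^\circ$, such that:
\begin{enumerate}
\item every semisimple quasi-periodic isocrystal of rank $n$ over $L$ is isomorphic to $\cE_z$ for some $z \in N^\circ(L)$;
\item restriction to the curves defines a proper morphism $\pi : N^\circ \to M^\circ$;
\item for every representation $T$ of $\mathrm{GL}_n$, the function $\dim H^i(X,T(\cE_z))$ is upper semicontinuous for the Zariski topology.
\end{enumerate}
\end{prop}

\pf
Let $x \in X(\Fq)$. For a $\cV$-algebra $A$ in which $p$ is nilpotent, consider the pairs $(\cE,\alpha)$ where $\cE$ is an $A$-flat crystal on $X$ and $\alpha : \cE_{|x} \to A^n$ is a linear map. We require that on each geometric fibre, $\cE$ be semistable with Hilbert polynomial $nP$, and that $\alpha$ kill no nonzero horizontal subsheaf with the same reduced Hilbert polynomial. Such a pair has no automorphism: if $\alpha u = 0$, then $\alpha$ kills the image of $u$. Let $N_x$ be the functor of isomorphism classes.

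We first work modulo $p$. Let $R$ be Simpson's parameter scheme for semistable connections on $X$, with its action of $\mathrm{SL}_N$. The maps $\alpha$ form a cone, affine over $R$, and we apply the Hilbert--Mumford criterion to it over affine open subsets of the quotient of $R$. A one-parameter subgroup has a limit in $R$ exactly when it comes from a filtration by horizontal subsheaves with the same reduced Hilbert polynomial. If the subgroup is nontrivial, the first step has positive weight, and the limit exists in the cone only if $\alpha$ kills this step. Conversely, if $\alpha$ kills such a subsheaf, a filtration with two steps sends $\alpha$ to zero. Our condition is therefore equivalent both to stability and to semistability. The action of $\mathrm{GL}_N$ on this locus is free. Thus $N_x\otimes\Fq$ is a scheme, projective over the moduli space of semistable connections. In particular, its nilpotent locus is proper.

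Next, $N_x\otimes\cV/p^\nu$ is an algebraic space by Artin's criterion, in the form of \cite{Hall}, Theorem A. This asks for a limit preserving, homogeneous stack, with effective formal objects and coherent automorphism, deformation and obstruction functors. The first two conditions hold as for flat modules of finite presentation. Along an extension of square zero with ideal $I$, the liftings of $\cE$ are governed by the de Rham cohomology of $R\mathcal Hom(\cE,\cE)\otimes^L I$, and those of $\alpha$ by $R\mathrm{Hom}_A(Lx^*\cE,I^n)$. Both are of the form $\mathcal P\otimes^L_A I$ with $\mathcal P$ perfect, because $X$ is smooth and proper. This gives coherence. Effectivity is known modulo $p$, and it lifts along each power of $p$ because coherent functors commute with completion on finite modules. A thickening of a scheme is a scheme, so $N_x$ is a separated formal scheme of finite type over $\cV$.

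The Jordan--H\"older factors of our semistable connections form a bounded family. After extending $\Fq$, there is thus a finite set of points $x$ such that, for each connection, all its factors are locally free at one of these points. At such a point, any isomorphism $\alpha$ satisfies our condition. Let $N$ be the disjoint union of the corresponding $N_x$, and $N^\circ \subset N_K$ the tube of the nilpotent locus. Assertion 1 follows from Lemma \ref{lattice}.

If a closed point of the special fibre of $N$ is not nilpotent, the corresponding sheaf is locally free along a general linear curve, and its restriction to this curve is not nilpotent. These conditions are open, so finitely many curves serve for all such points. Restriction defines a morphism $\pi$ from the compact space $N_K$ to the product of the analytified moduli spaces of these curves. By construction, $\pi^{-1}(M^\circ)$ and $N^\circ$ have the same rigid points. Their complements are compact analytic domains, so they are equal. Hence $N^\circ \to M^\circ$ is topologically proper. As the tube of a proper scheme, $N^\circ$ has no boundary (\cite{Temkin}, section 4). This proves assertion 2.

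Finally, the de Rham cohomology of a derived tensor product of copies of $\cE$ and its dual is a perfect complex on $N$ that commutes with base change, as one checks modulo $p$. After inverting $p$, the cohomology of $T(\cE)$ is a direct factor of a sum of such complexes. This gives assertion 3.
$\Box$

\section{Cohomology and monodromy}

The \emph{monodromy group} of an isocrystal is its Tannakian group over an algebraic closure of the coefficient field, with any Frobenius structure forgotten. A connected semisimple subgroup of $\mathrm{GL}_n$ has a conjugate defined over $\mathbf Q$, so such groups can be compared over different fields.

\begin{thm} \label{main}
Let $E$ be a semisimple quasi-periodic isocrystal of rank $n$ on $X$, and $\mathcal T$ a finite set of representations of $\mathrm{GL}_n$. There exist a semisimple arithmetic isocrystal $E'$ and, for each $\ell \neq p$, a semisimple $\overline{\mathbf Q}_\ell$-local system $E_\ell$ on $X_{\overline{\mathbf F}_q}$, all of rank $n$, such that for all $i$ and all $T \in \mathcal T$,
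$$
\dim H^i(X,T(E)) = \dim H^i(X,T(E')) = \dim H^i(X_{\overline{\mathbf F}_q},T(E_\ell)).
$$
The objects $E'$ and $E_\ell$ come from a pure compatible system over a finite extension of $\Fq$. If the monodromy group $G$ of $E$ is connected semisimple, they may be chosen with monodromy group $G$.
\end{thm}

\pf
We use the notation of Proposition \ref{moduli}, and let $C$ be one of the curves. Write $h(E)$ for the list of the numbers $\dim H^i(X,T(E))$, ordered componentwise. Note that $h(E_1) \leq h(E_1^{\rm ss})$ for any isocrystal $E_1$.

Let $N_1 \subset N^\circ$ be the closed locus where $h \geq h(E)$, and $N_2 \subset N_1$ the closed locus where moreover $h \neq h(E)$. Since $\pi$ is proper, their images $\Sigma_1$ and $\Sigma_2$ are Zariski closed in $M^\circ$ (\cite{Berkovich}, 3.3.6). The restrictions of $E$ define a point $x \in \Sigma_1(L)$, with $F^m(x) = \tau(x)$.

We claim that $x \notin \Sigma_2$. Otherwise, over a finite extension of $L$, there is an isocrystal $E_2$ in $N_2$ whose restriction to $C$ has the same semisimplification as that of $E$. Proposition \ref{lefschetz} gives $E_2^{\rm ss} \simeq E$. Hence $h(E_2) \leq h(E)$, which is absurd.

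Let $Z$ be the Zariski closure of $x$ in $M$. Any closed subspace defined over $K$ that contains $x$ also contains $\tau(x)$, and conversely. Therefore $Z$ is stable under $F^m$ and is contained in $F^{-m}(\Sigma_1)$, and $x \notin F^{-m}(\Sigma_2)$. These inverse images are closed in $M$ because $F(M) \subset M^\circ$. By Theorem \ref{density}, $Z$ has a periodic rigid point outside $F^{-m}(\Sigma_2)$. Its image $y$ under $F^m$ is a periodic point of $\Sigma_1\setminus\Sigma_2$.

Let $E_1$ be a rigid point of $N_1$ over $y$, and put $E' = E_1^{\rm ss}$. The restriction of $E'$ to $C$ is arithmetic by Proposition \ref{reduced}. By full faithfulness, $E'$ is arithmetic. It is therefore itself a point of $N^\circ$ over $y$. We have $h(E') \geq h(E_1) \geq h(E)$ and $y \notin \Sigma_2$, so that $h(E') = h(E)$.

Assume now that $G$ is connected semisimple. By Proposition \ref{lefschetz}, monodromy groups can be computed on $C$. There are finitely many irreducible representations of $G$ such that no proper closed subgroup is irreducible on all of them (\cite{BGGT}, section 4). We can thus choose a representation $T_0$ of $\mathrm{GL}_n$ such that $G$ is the pointwise stabilizer of $T_0^G$ and every proper reductive subgroup of $G$ has more invariants. A semisimple connection $E_0$ then has monodromy $G$ if and only if the horizontal sections of $T_0(E_0)$ form a conjugate of $T_0^G$ in a fibre. This is a constructible condition on $\cM_K$. Hence it holds on a set $Y_1\setminus Y_2$ containing $x$, with $Y_1$ and $Y_2$ closed and defined over $K$. We run the above argument with $\Sigma_1\cap Y_1$ and $\Sigma_2\cup Y_2$, and find $E'$ with monodromy $G$.

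Finally, after finite extensions of $\Fq$ and of the coefficients, we give each absolutely simple factor of $E'$ a Frobenius structure with determinant of finite order. It is pure of weight $0$ and has an irreducible $\ell$-adic companion for every $\ell \neq p$ \cite{Abe,AE}. Let $E_\ell$ be the sum of these companions. Then $T(E')$ and $T(E_\ell)$ have the same $L$-function. Their $i$-th cohomology spaces are pure of weight $i$, by \cite{Kedlaya} and Deligne's theorem, so they have the same dimension. Semisimple companions have the same geometric monodromy group when one of these groups is connected \cite{DAddezio}.
$\Box$

We end with two consequences whose statements involve only the \'etale fundamental group $\Pi = \pi_1(X_{\overline{\mathbf F}_q})$. All representations are continuous.

\begin{cor} \label{reps}
Let $\ell \neq p$. If $\Pi$ has an irreducible representation of dimension $n$ over $\overline{\mathbf Q}_p$, it has one over $\overline{\mathbf Q}_\ell$. If $G$ is connected semisimple and $\Pi$ has a Zariski dense representation in $G(\overline{\mathbf Q}_p)$, it has one in $G(\overline{\mathbf Q}_\ell)$.
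\end{cor}

\pf
Representations of $\Pi$ over a finite extension of $\mathbf Q_p$ are equivalent to unit-root $F$-isocrystals on $X_{\overline{\mathbf F}_q}$ \cite{Crew}. Let $E$ correspond to a semisimple representation $\rho$. The socle of $E$ is stable under Frobenius, so it is a direct factor, and $E$ is semisimple. For any $T$, the space $H^0(X,T(E))$ is unit-root over an algebraically closed field. It is therefore spanned by its Frobenius invariants, which are $T(\rho)^\Pi$. The monodromy groups of $E$ and $\rho$ are thus reductive with the same invariants, so they coincide. We apply Theorem \ref{main}, with the adjoint representation in $\mathcal T$ to detect irreducibility.
$\Box$

\begin{cor}
If $\Pi$ has a representation over $\overline{\mathbf Q}_p$ with infinite image, it has one over $\overline{\mathbf Q}_\ell$ for every $\ell \neq p$. In particular, $\Pi$ is never an infinite $p$-adic Lie group.
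\end{cor}

\pf
Using induced representations, we may replace $X$ by a finite \'etale covering and assume that the Zariski closure of the image is connected. If it is not solvable, we apply Corollary \ref{reps} to its quotient by the radical. Otherwise $\Pi$ maps onto $\mathbf Z_p$. The Picard variety of $X$ is then nonzero, and $\Pi$ maps onto $\mathbf Z_\ell$.

An infinite compact $p$-adic Lie group has a $p$-adic representation with infinite image, whereas all its $\ell$-adic representations have finite image. This gives the last assertion.
$\Box$

\begin{thebibliography}{99}

\bibitem{Abe} T. Abe. Langlands correspondence for isocrystals and the existence of crystalline companions for curves. {\em J. Amer. Math. Soc.} 31, 2018.

\bibitem{AE} T. Abe and H. Esnault. A Lefschetz theorem for overconvergent isocrystals with Frobenius structure. {\em Ann. Sci. \'Ec. Norm. Sup\'er.} 52, 2019.

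\bibitem{AY} T. Abe and H. Yu. A Lefschetz fixed-point formula for moduli of isocrystals. arXiv:2612.37293, 2026.

\bibitem{Berkovich} V. G. Berkovich. {\em Spectral theory and analytic geometry over non-Archimedean fields}. Amer. Math. Soc., 1990.

\bibitem{Berthelot} P. Berthelot. Cohomologie rigide et cohomologie rigide \`a supports propres, premi\`ere partie. {\em Pr\'epublication de l'IRMAR} 96-03, 1996.

\bibitem{BGGT} E. Breuillard, B. Green, R. Guralnick and T. Tao. Strongly dense free subgroups of semisimple algebraic groups. {\em Israel J. Math.} 192, 2012.

\bibitem{Crew} R. Crew. $F$-isocrystals and $p$-adic representations. {\em Proc. Sympos. Pure Math.} 46, part 2, 1987.

\bibitem{DAddezio} M. D'Addezio. The monodromy groups of lisse sheaves and overconvergent $F$-isocrystals. {\em Selecta Math.} 26, 2020.

\bibitem{dJ} A. J. de Jong. A conjecture on arithmetic fundamental groups. {\em Israel J. Math.} 121, 2001.

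\bibitem{dS} J. P. dos Santos. The homotopy exact sequence for the fundamental group scheme and infinitesimal equivalence relations. {\em Algebr. Geom.} 2, 2015.

\bibitem{Drinfeld} V. Drinfeld. On a conjecture of Kashiwara. {\em Math. Res. Lett.} 8, 2001.

\bibitem{EG} H. Esnault and M. Groechenig. Rigid connections and $F$-isocrystals. {\em Acta Math.} 225, 2020.

\bibitem{EK} H. Esnault and M. Kerz. Density of arithmetic representations of function fields. {\em \'Epijournal G\'eom. Alg\'ebrique} 6, 2022.

\bibitem{ES} H. Esnault and A. Shiho. Convergent isocrystals on simply connected varieties. {\em Ann. Inst. Fourier} 68, 2018.

\bibitem{Fakhruddin} N. Fakhruddin. Questions on self maps of algebraic varieties. {\em J. Ramanujan Math. Soc.} 18, 2003.

\bibitem{Hall} J. Hall. Openness of versality via coherent functors. {\em J. Reine Angew. Math.} 722, 2017.

\bibitem{HL95} D. Huybrechts and M. Lehn. Framed modules and their moduli. {\em Internat. J. Math.} 6, 1995.

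\bibitem{HL} D. Huybrechts and M. Lehn. {\em The geometry of moduli spaces of sheaves}. Second edition, Cambridge University Press, 2010.

\bibitem{Kedlaya} K. S. Kedlaya. Fourier transforms and $p$-adic ``Weil II''. {\em Compos. Math.} 142, 2006.

\bibitem{Langer14} A. Langer. Semistable modules over Lie algebroids in positive characteristic. {\em Doc. Math.} 19, 2014.

\bibitem{Langer21} A. Langer. Moduli spaces of semistable modules over Lie algebroids. arXiv:2107.03128, 2021.

\bibitem{Laszlo} Y. Laszlo. A non-trivial family of bundles fixed by the square of Frobenius. {\em C. R. Acad. Sci. Paris} 333, 2001.

\bibitem{LP} C. Lazda and A. P\'al. A homotopy exact sequence for overconvergent isocrystals. {\em Forum Math. Sigma} 9, 2021.

\bibitem{LeStum} B. Le Stum. The overconvergent site II. Cohomology. Preprint, 2007.

\bibitem{Monsky} P. Monsky. Formal cohomology III. Fixed point theorems. {\em Ann. of Math.} 93, 1971.

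\bibitem{Serre} J.-P. Serre. Endomorphismes compl\`etement continus des espaces de Banach $p$-adiques. {\em Publ. Math. IH\'ES} 12, 1962.

\bibitem{Seshadri} C. S. Seshadri. Geometric reductivity over arbitrary base. {\em Adv. Math.} 26, 1977.

\bibitem{Simpson} C. T. Simpson. Moduli of representations of the fundamental group of a smooth projective variety I. {\em Publ. Math. IH\'ES} 79, 1994.

\bibitem{Temkin} M. Temkin. On local properties of non-Archimedean analytic spaces. {\em Math. Ann.} 318, 2000.

\bibitem{vdK} W. van der Kallen. Good Grosshans filtration in a family. arXiv:1109.5822.

\end{thebibliography}
\end{document}
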